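# A Dehn invariant for unimodular scissors congruence, and a counterexample to the Haase–McAllister conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Haase and McAllister conjectured that a rational polytope whose Ehrhart function is a polynomial can be cut up and reassembled, by unimodular maps, into lattice simplices. We disprove this in every dimension $n\ge2$, even when irrational cuts are allowed. The obstruction is a Dehn invariant whose angles are modular symbols. We also give a complete, computable set of invariants for rational polygons that contain a point of every denominator. As a consequence, the conjecture holds for polygons whose vertices have denominators in $\{1,\dots,10,12\}$. It fails for every other denominator.

## 1. Introduction

Let $n\ge2$ and $G=\mathrm{GL}_n(\mathbb Z)\ltimes\mathbb Z^n$. Polytopes are convex. The *denominator* of $v\in\mathbb Q^n$ is the least $N\ge 1$ with $Nv\in\mathbb Z^n$. The points of denominator $N$ form one $G$-orbit $O_N$. Put $L_X(k)=|kX\cap\mathbb Z^n|$. A rational polytope $P$ is *pseudo-integral* if $L_P$ is a polynomial.

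Write $X\sim_{\mathbb R}Y$ if $X=\bigsqcup T_i$ and $Y=\bigsqcup g_iT_i$ for finitely many relatively open simplices $T_i$ and elements $g_i\in G$. Write $X\sim Y$ if the $T_i$ can be chosen rational.

**Conjecture** (Haase–McAllister [HM, Conjecture 3.2]). *Every pseudo-integral polytope is equidecomposable with a disjoint union of relatively open lattice simplices.*

They also asked for an analogue of the Dehn invariant [HM, Problem 4.5]. Their definition allows irrational pieces, while later work uses rational ones. Our counterexamples apply to both readings.

### Previous results

Haase and McAllister verified the conjecture for the triangles of McAllister and Woods [MW] and for Stanley's pyramid. Kasprzyk and Wormleighton [KW] explained period collapse for duals of Fano polygons by mutations. Bohnert [Bo] studied the half-integral planar case.

Lattice polytopes with equal Ehrhart polynomials are equidecomposable. Erbe, Haase and Santos [EHS] proved this in dimension three, and Liu, Tang and Tao [LTT] recently proved it in all dimensions.

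For rational polygons, Turner and Wu [TW1] showed that the analogous statement fails, using weights on edges. Their examples are not pseudo-integral. In [TW2] they gave a criterion for $P\sim Q$ that requires infinitely many checks, and conjectured that a finite procedure exists. Their obstructions concern only the plane and rational pieces.

### New results

**Theorem 1.** *The triangle*
$$T=\operatorname{conv}\{(0,0),\ (-13,8),\ (\tfrac{37}{11},\tfrac{138}{11})\}$$
*has $L_T(k)=95k^2+k+1$. For every $n\ge2$, the pseudo-integral polytope $T\times[0,1]^{n-2}$ is not $\sim_{\mathbb R}$-equivalent to a disjoint union of relatively open lattice simplices.*

Let $\mathcal A$ be the abelian group with generators $\langle\alpha,\beta\rangle$, for $\alpha,\beta\in\mathbb Q/\mathbb Z$, and relations
$$\langle\alpha,\beta\rangle=\langle\beta,\alpha\rangle,\qquad \langle\alpha,\beta\rangle=\langle\alpha,\alpha+\beta\rangle+\langle\alpha+\beta,\beta\rangle .$$
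It is the direct sum of finitely presented groups $\mathcal A_N$, where $\mathcal A_N$ is spanned by the pairs that generate $\frac1N\mathbb Z/\mathbb Z$. Taking $\beta=0$ gives $\langle\alpha,\alpha\rangle=0$. In particular $\mathcal A_1=0$.

Let $P$ be a rational polygon with support function $h_P$. Let $\xi_i$ be the primitive generators, in cyclic order, of a unimodular refinement of its normal fan. Define
$$D(P)=\sum_i\langle h_P(\xi_i),h_P(\xi_{i+1})\rangle\in\mathcal A .$$
Let $W_\alpha(P)$ be the total lattice length of the edges whose primitive outer normal $\xi$ has $h_P(\xi)\equiv\alpha \pmod 1$. This is a form of the Turner–Wu weight. Call a set *ample* if the closure of its interior meets every $O_N$. For example, every polygon containing two lattice points is ample.

**Theorem 2.** *Ample rational polygons satisfy $P\sim Q$ if and only if $L_P=L_Q$, $D(P)=D(Q)$, and $W_\alpha(P)=W_\alpha(Q)$ for all $\alpha\ne0$.*

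For ample polygons this gives the finite procedure conjectured in [TW2]. We make no completeness claim for other polygons or in higher dimensions.

**Theorem 3.** *Let $\mathcal N=\{1,2,\dots,10,12\}$.*

(a) *A pseudo-integral polygon $P$ satisfies the conjecture with rational pieces if and only if $D(P)=0$.*

(b) *This holds whenever every vertex of $P$ has denominator in $\mathcal N$.*

(c) *For each $N\notin\mathcal N$ there is a pseudo-integral triangle with vertex denominators $1,1,N$ that violates the conjecture, even for $\sim_{\mathbb R}$. So do its products with unit cubes.*

The set $\mathcal N$ appears because it is the set of $N$ for which the modular curve $X_1(N)$ has genus zero.

### Method

Freyer, Ludwig and Rubey [FLR, §7] construct valuations on lattice polygons that do not come from Ehrhart theory. They subdivide the cone at each vertex into unimodular cones and sum a rational function satisfying
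$$f(a,b)=f(b,a)=-f(-a,b),\qquad f(a,b)=f(a,a+b)+f(a+b,b).\tag{1}$$
We use their construction, but solve (1) over $\mathbb Z/N$ and evaluate $f$ at the coordinates of the vertex itself. Over $\mathbb Z/N$, equations (1) are a form of Manin's relations for modular symbols [Ma]. Groups similar to $\mathcal A_N$ occur in birational geometry [KPT].

Sections 2–4 prove Theorem 1, and Sections 5–7 prove Theorems 2 and 3. We use standard facts on Ehrhart theory and Dedekind sums from [BR], on group homology from [Br], and on modular curves from [DS].

## 2. Exterior angles

Here $n=2$. Let $\mathbb S$ be the circle of rays in the dual plane, oriented counterclockwise. We identify rational rays with their primitive generators.

For $v\in\mathbb Q^2$, let $C_v$ be a copy of the group of integer-valued step functions on $\mathbb S$ with finitely many jumps, all at rational rays. Values at rational rays are ignored. Elements of $C=\bigoplus_vC_v$ are called *chains*. The group $G$ acts on $C$, affinely on $v$ and by the inverse transpose on $\mathbb S$.

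The *arc* $(v;\xi,\eta)\in C_v$ is the indicator function of the counterclockwise arc from $\xi$ to $\eta$. It is *unimodular* if $\det(\xi,\eta)=1$. We write $M_G$ for the coinvariants of a $G$-module $M$.

**Lemma 4.** *There is an isomorphism $D:C_G\to\mathcal A$ that sends each unimodular arc $(v;\xi,\eta)$ to $\langle\xi(v),\eta(v)\rangle$.*

*Proof.* Every step function is constant on the cones of some unimodular fan, and any two such fans have a common unimodular refinement. Every unimodular subdivision of a unimodular plane cone arises by repeatedly inserting the sum of two adjacent generators [FLR, §7]. Hence $C$ is presented by the unimodular arcs and the relations
$$(v;\xi,\eta)=(v;\xi,\xi+\eta)+(v;\xi+\eta,\eta).$$
Use $\xi,\eta$ as coordinates. Then two unimodular arcs lie in the same $G$-orbit exactly when their unordered pairs $\{\xi(v),\eta(v)\}$ agree modulo $\mathbb Z$. ∎

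For a rational polytope $P\subset\mathbb R^2$, let $\nu(P)\in C$ be the sum of the normal cones at its vertices. Then $D(P)=D(\nu(P))$, so $D(P)$ is well defined.

An *angle function modulo $N$* is a homomorphism $\omega:\mathcal A\to\mathbb R$ that vanishes on $\mathcal A_M$ for $M\ne N$ and on the images of all half circles. We also regard $\omega$ as a function on chains. A half circle has image $\langle\alpha,\beta\rangle+\langle\beta,-\alpha\rangle$. So every real solution $f$ of (1) on $(\mathbb Z/N)^2$ gives an angle function, defined on $\mathcal A_N$ by $\omega\langle a/N,b/N\rangle=f(a,b)$.

## 3. A Dehn invariant in every dimension

Let $R$ be a ridge (a face of codimension two) of a rational $n$-polytope $P\subset\mathbb R^n$. Choose an affine map $\psi:\mathbb R^n\to\mathbb R^2$ with $\psi(\mathbb Z^n)=\mathbb Z^2$ that contracts $R$ to a point. Let $\omega(R,P)$ be the value of $\omega$ on the normal cone of $\psi(P)$ at the vertex $\psi(R)$. Volumes in the fibres of $\psi$ are normalized by the lattice parallel to them. A point has volume $1$ when $n=2$.

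**Proposition 5.** *Let $\omega$ be an angle function modulo $N\ge3$. There is a $G$-invariant real function $\Delta$ on all $n$-polytopes in $\mathbb R^n$, rational or not, with these properties.*

(a) *If $\sum c_i1_{P_i}=0$ almost everywhere, then $\sum c_i\Delta(P_i)=0$.*

(b) *If $P$ is rational, then $\Delta(P)=\sum_R\operatorname{vol}(R)\,\omega(R,P)$, summed over the ridges of $P$.*

*Proof.* **Step 1: an angular coordinate.** Fix a point $v\in\mathbb Q^2$ of denominator $N$, with stabilizer $G_v$ in the planar group. Let $\ell_\xi$ be the line through $v$ with normal $\xi$. Since $\omega$ vanishes on half circles, there is a function $\theta$ on the rational lines through $v$ such that
$$\theta(\ell_\eta)-\theta(\ell_\xi)=\omega(v;\xi,\eta).$$
Regard $\theta$ as a function on the points $x\neq v$ of these lines. Invariance of $\omega$ gives constants $\beta(g)$ with
$$\theta(gx)=\det(g)\,\theta(x)+\beta(g)\qquad(g\in G_v).\tag{2}$$
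The maps $t\mapsto\det(g)t+\beta(g)$ form an action of $G_v$ on $\mathbb R$.

We extend $\theta$ to $\mathbb R^2\setminus\{v\}$ so that (2) still holds. It suffices to define it on one line $\ell$ in each orbit of irrational lines through $v$, equivariantly for the stabilizer of $\ell$.

An integer matrix that fixes a vector of irrational slope is the identity. So the stabilizer embeds in $\mathbb R^\times$ through its eigenvalue on $\ell$. The eigenvalue $-1$ would force the linear part to be $-I$, which is impossible because $2v\notin\mathbb Z^2$. If the stabilizer is nontrivial, the slope of $\ell$ is quadratic and the eigenvalues are units of that real quadratic field. The stabilizer is then infinite cyclic, generated by some $g$ with eigenvalue $e$, where $|e|\neq1$. On $\ell$ put
$$\theta(x)=\begin{cases}0&\text{if the stabilizer is trivial},\\ \beta(g)\log|x-v|/\log|e|&\text{if }\det g=1,\\ \beta(g)/2&\text{if }\det g=-1.\end{cases}$$
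This gives the required extension. It is locally integrable on each line through $v$.

**Step 2: one axis.** An *axis* is a set $A=\psi^{-1}(v)$, where $\psi$ is affine and $\psi(\mathbb Z^n)=\mathbb Z^2$. The axis determines $\psi$ up to composition with $G_v$.

Let $P$ be any $n$-polytope, and let $F$ be a facet whose hyperplane contains $A$. Then $\psi(F)$ spans a line $\ell_F$ through $v$. Orient this line so that $\psi(P)$ lies on its left. The function
$$\rho_F(y)=\operatorname{vol}(F\cap\psi^{-1}y)$$
on $\ell_F$ is piecewise polynomial with compact support. Its distributional derivative $d\rho_F$ has total mass zero, and consists of a bounded density and finitely many atoms.

Put $\sigma_A(P)=\sum_Fd\rho_F$, summed over these facets. The function $\rho_F$ jumps at $v$ only if $F\cap A$ is a ridge $R$. In that case the two facets through $R$ have jumps $+\operatorname{vol}R$ and $-\operatorname{vol}R$. So $\sigma_A(P)$ has no atom at $v$, and we may define
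$$\Delta_A(P)=-\int_{\mathbb R^2\setminus\{v\}}\theta\,d\sigma_A(P).$$
Replacing $\psi$ by $g\psi$ replaces $\sigma_A$ by $\det(g)\,g_*\sigma_A$. By (2), and because the total mass is zero, $\Delta_A$ is unchanged. It follows that $\Delta_{gA}(gP)=\Delta_A(P)$ for all $g\in G$.

Fix an oriented line $\ell$ through $v$. Take the jump of $1_P$ across the hyperplane $\psi^{-1}\ell$ (left minus right), integrate it over the fibres of $\psi$, and differentiate along $\ell$. The result is $d\rho_F$ if that hyperplane contains a facet $F$, and is zero otherwise. These operations are linear in $1_P$, so $\Delta_A$ satisfies (a).

**Step 3: summing over axes.** If the hyperplane of $F$ is rational, then $\theta$ is constant on $\ell_F\setminus\{v\}$. So $F$ contributes $\theta(\ell_F)$ times the jump of $\rho_F$ at $v$. This is zero unless $A$ is the affine hull of a ridge. An irrational hyperplane contains at most one axis, since two axes would span it.

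Hence $\Delta(P)=\sum_A\Delta_A(P)$ is a finite sum. It is $G$-invariant and satisfies (a). If $P$ is rational, a ridge $R$ that spans an axis and has normal cone $(v;\xi,\eta)$ contributes
$$\operatorname{vol}(R)\big(\theta(\ell_\eta)-\theta(\ell_\xi)\big)=\operatorname{vol}(R)\,\omega(R,P).$$
All other ridges have $\omega(R,P)=0$. This proves (b). ∎

**Corollary 6.** *Let $\omega$ be as above, and let $P$ be a rational polygon with exactly one non-lattice vertex. If $\omega(D(P))\ne0$, then $P\times[0,1]^{n-2}$ is not $\sim_{\mathbb R}$-equivalent to a disjoint union of relatively open lattice simplices.*

*Proof.* A ridge containing a lattice point contributes zero in (b). So $\Delta$ vanishes on lattice simplices, while $\Delta(P\times[0,1]^{n-2})=\omega(D(P))$. By (a) and invariance, $\Delta$ is preserved by equidecomposition. ∎

## 4. Proof of Theorem 1

Let $v=(37/11,138/11)$.

### The Ehrhart function is a polynomial

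The cone over $T$ is generated by $g_0=(37,138,11)$, $g_1=(0,0,1)$ and $g_2=(-13,8,1)$. Therefore
$$1+\sum_{k\ge1}L_T(k)t^k=\frac{h(t)}{(1-t)^2(1-t^{11})},\qquad h(t)=\sum t^z .$$
The last sum runs over the lattice points $(x,y,z)$ of the half-open parallelepiped spanned by the $g_i$, so $\deg h<13$. It suffices to show that $h(\zeta)=0$ for $\zeta=e^{2\pi i/11}$. Indeed, the eleventh cyclotomic polynomial then divides $h$, and the only pole is $t=1$.

The map
$$p(x,y,z)=(3x-2y+15z,\ -10x+3y-4z)$$
sends $\mathbb Z^3$ onto $\mathbb Z^2$ with kernel $\mathbb Zg_0$. We have $p(g_1)=(15,-4)$ and $p(g_2)=10\cdot(-4,15)$. So $p$ maps the lattice points of the parallelepiped bijectively onto those of the half-open parallelogram spanned by $p(g_1)$ and $p(g_2)$.

The form $\chi(r,s)=-2r+6s$ satisfies $\chi(p(x,y,z))\equiv z\pmod{11}$. Hence $h(\zeta)/(1-\zeta)^2$ is the rational generating function of the cone spanned by $(15,-4)$ and $(-4,15)$, evaluated at the character $\zeta^\chi$.

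Subdivide this cone unimodularly by the vectors
$$(15,-4),\ (4,-1),\ (1,0),\ (0,1),\ (-1,4),\ (-4,15).$$
Their $\chi$-values are $a_j\equiv(-3)^j\pmod{11}$ for $j=0,\dots,5$. Put $c_j=\cot(\pi a_j/11)$ and $x_j=\zeta^{a_j}/(1-\zeta^{a_j})=(-1+ic_j)/2$. Summing over the relatively open cones gives
$$\frac{h(\zeta)}{(1-\zeta)^2}=1+\sum_{j=0}^5x_j+\sum_{j=0}^4x_jx_{j+1}=\frac{i(c_0+c_5)}4-\frac14\Big(3+\sum_{j=0}^4c_jc_{j+1}\Big).$$
Since $a_5\equiv-a_0$, we have $c_0+c_5=0$. The residues $\pm a_0,\dots,\pm a_4$ are all ten nonzero residues. Therefore
$$\sum_{j=0}^4c_jc_{j+1}=-\frac12\sum_{a=1}^{10}\cot\frac{\pi a}{11}\cot\frac{3\pi a}{11}=-22\,s(3,11)=-3 .$$
Here the Dedekind sum, computed from its definition, is $s(3,11)=\frac{2}{484}(45-7-35+27+3)=\frac3{22}$. Thus $h(\zeta)=0$.

The area of $T$ is $95$ and its lattice perimeter is $1+\frac1{11}+\frac{10}{11}=2$. Pick's theorem, applied when $11\mid k$, now gives $L_T(k)=95k^2+k+1$.

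### The Dehn invariant is nonzero

Define $f$ on $(\mathbb Z/11)^2$ to be symmetric and odd in each variable, with
$$f(1,3)=f(1,4)=f(4,5)=1,\qquad f(2,3)=f(2,5)=-1,$$
and $f(a,b)=0$ for all other $0\le a\le b\le5$.

The last equation of (1) says that $f(a,b)+f(b,c)+f(c,a)=0$ whenever $a+b+c=0$. For the triples $(a,-a,0)$ and $(a,a,-2a)$, every term vanishes. Up to order and overall sign, the remaining triples are
$$(1,2,-3),\quad(1,3,-4),\quad(1,4,-5),\quad(2,3,-5),\quad(2,4,5).$$
For each of them the three terms are $0,1,-1$ in some order. So $f$ defines an angle function $\omega$ modulo $11$.

The outer normals of $T$ at $v$ are $(138,-37)$ and $(-5,18)$. In the following subdivision of the normal cone, consecutive vectors have determinant $1$:
$$\begin{gathered}(138,-37),\ (97,-26),\ (56,-15),\ (15,-4),\ (4,-1),\\ (1,0),\ (0,1),\ (-1,4),\ (-3,11),\ (-5,18).\end{gathered}$$
The corresponding values of $11\,\xi(v)$ modulo $11$ are
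$$0,\ 1,\ 2,\ 3,\ -1,\ 4,\ -5,\ -2,\ -1,\ 0.$$
Summing $f$ over consecutive pairs gives
$$\omega(D(T))=0+0-1-1-1-1-1+0+0=-5 .$$
Corollary 6 completes the proof. ∎

## 5. The scissors group of the plane

Let $\Pi$ be the group generated by the indicator functions of rational polytopes, of any dimension, in $\mathbb R^2$. Let $\Pi_0$ be the subgroup generated by lattice polytopes, and put $K=\Pi_G$.

A *flag* is a pair $(v,\xi)$ with $v\in\mathbb Q^2$ and $\xi$ primitive. It determines the half-plane $\{x:\xi(x)\le\xi(v)\}$. The *level* of the flag, or of the half-plane, is $\xi(v)\bmod1$. Levels classify rational half-planes up to $G$. Level zero means that the boundary line contains lattice points; we then say *reticular*.

The jumps of a chain form a formal sum of flags, with $(v;\xi,\eta)$ giving $(v,\eta)-(v,\xi)$. Replacing each flag by its half-plane defines a boundary map $\partial$. It satisfies $\partial(gc)=\det(g)\,g\,\partial c$.

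The next lemma is a planar form of the known description of polytope groups by normal cones (compare [Mo]).

**Lemma 7.** *The map $\nu$ extends to a $G$-isomorphism $\Pi\to\ker\partial$. It maps $\Pi_0$ onto the cycles supported at lattice points.*

*Proof.* For irrational $\xi$, the value of $\nu(P)$ at $(v,\xi)$ is the drop in the Euler characteristic of $P\cap\{\xi\ge t\}$ as $t$ passes $\xi(v)$. This is linear in $1_P$, so $\nu$ extends to $\Pi$. It is equivariant, and $\partial\nu=0$.

*Injectivity.* Suppose $\sum c_i\nu(P_i)=0$. Then the formal sum $\sum c_i[h_{P_i}(\xi)]$ of real numbers vanishes for all irrational $\xi$, and by continuity for all $\xi$. In particular $\sum c_i=0$. Fix a point $x$. The open arcs $U_i=\{\xi:\xi(x)>h_{P_i}(\xi)\}$ satisfy $\sum c_i1_{U_i}=0$ everywhere, and $U_i$ is empty exactly when $x\in P_i$. Taking Euler characteristics gives $\sum_{x\notin P_i}c_i=0$. Hence $\sum c_i1_{P_i}(x)=0$.

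*Surjectivity.* Let $z$ be a cycle supported on a finite set $V$, and fix $o\in V$. The jumps of $z$ are a sum of terms $(v,\xi)-(w,\xi)$ with $v\neq w$ in $V$ and $\xi(v)=\xi(w)$. Call a term *radial* if $o\in\{v,w\}$.

If $o,v,w$ are collinear, the term is a difference of radial terms. Otherwise let $S=\operatorname{conv}(o,v,w)$. Up to sign and radial terms, the term then equals the jumps of $\nu(S)$ or of $\nu([v,w])-\nu(S)$. So we may assume that all terms are radial.

The component of $z$ at $v\ne o$ can now jump only at the two normals of $[o,v]$. We remove it by subtracting multiples of $\nu([o,v])$ and $\nu(\{v\})$. The remaining cycle is supported at $o$, so it has no jumps and is a multiple of $\nu(\{o\})$. All polytopes used have their vertices in $V$, which proves the last assertion too. ∎

Thus $D$ is defined on $K$, and so is $L$. So is $W_\alpha$: for $\varphi\in\Pi$, sum over the half-planes $H$ of level $\alpha$ the integral, along the boundary line of $H$, of $\varphi$ minus its limit from outside $H$.

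### Working modulo lattice polytopes

Put $\bar K=(\Pi/\Pi_0)_G$ and $\bar C=\bigoplus_{v\notin\mathbb Z^2}C_v$. Let $\mathcal H$ be the set of non-reticular rational half-planes. Let $\bar\partial:\bar C\to\mathbb Z[\mathcal H]$ be $\partial$ with the reticular terms deleted, and put $\bar Z=\ker\bar\partial$.

The difference of two reticular half-planes is the boundary of a chain at lattice points. To see this, choose a lattice point on each boundary line and rotate through a normal of the segment joining them. Lemma 7 therefore gives $\Pi/\Pi_0\cong\bar Z$.

So each $c\in\bar Z$ has a class $[c]\in\bar K$. The maps $D$ and $W_\alpha$, for $\alpha\ne0$, descend to $\bar K$. The map $L$ descends if its values are taken modulo polynomials, which we indicate by $\equiv$.

Let $\alpha=a/N\in(0,1)$ be in lowest terms. Put
$$H_\alpha=\{y\le\alpha\},\qquad q=((0,\alpha);e_1,e_2),\qquad g_{m,b}(x,y)=(x+my+b,\,y).$$
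Then $\bar\partial q=H_\alpha$, and
$$\kappa_\alpha(m,b)=[g_{m,b}\,q-q]$$
is a homomorphism $\mathbb Z^2\to\bar K$. It does not change if $q$ is replaced by another chain with the same $\bar\partial$.

Comparing normal cones shows that $\kappa_\alpha(0,1)$ is the class of $(0,1]\times[0,\alpha]$, and that $\kappa_\alpha(1,0)$ is the class of $\{0<x\le y\le\alpha\}$. Their Ehrhart functions are $k(\lfloor k\alpha\rfloor+1)$ and $\binom{\lfloor k\alpha\rfloor+1}{2}$. It also follows that $W_\alpha(\kappa_\alpha(m,b))=m\alpha+b$, and that $W_\beta\circ\kappa_\alpha=0$ for $\beta\ne0,\alpha$.

Define $\lambda_\alpha=\kappa_\alpha(N,-a)$ and $\lambda_0=0$. With $B_2(x)=\{x\}^2-\{x\}+\frac16$, the two Ehrhart functions above give
$$L_{\lambda_\alpha}(k)\equiv\tfrac N2B_2(k\alpha).\tag{3}$$

The orientation-preserving elements of $G$ that fix a rational line pointwise form an infinite cyclic group. Call its generators *primitive shears*. For the line $y=\alpha$ they are $g_{N,-a}^{\pm1}$. By conjugation, if $s$ is a primitive shear along the boundary of a half-plane $H$ of level $\alpha\neq0$, then
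$$[sc-c]=\pm\lambda_\alpha\quad\text{for every }c\in\bar C\text{ with }\bar\partial c=\pm H.\tag{4}$$
A half circle at a point of this line, running from $H$ to the opposite half-plane, is fixed by $s$. Adding it to a chain $c$ with $\bar\partial c=H$ shows that $\lambda_{1-\alpha}=\pm\lambda_\alpha$.

**Proposition 8.** *The common kernel of $D$ and the $W_\alpha$ ($\alpha\ne0$) on $\bar K$ is generated by the $\lambda_\alpha$ with $0<\alpha\le\frac12$.*

*Proof.* The sequence $0\to\bar Z\to\bar C\to\mathbb Z[\mathcal H]\otimes\det\to0$ of $G$-modules is exact. Lemma 4 and Shapiro's lemma turn its homology sequence into the exact sequence
$$\bigoplus_{\alpha\ne0}H_1(G_\alpha;\det)\longrightarrow\bar K\xrightarrow{\ D\ }\mathcal A .$$
Here $G_\alpha$ is the stabilizer of $H_\alpha$. It is the semidirect product of $\{g_{m,b}\}\cong\mathbb Z^2$ with the reflection $x\mapsto-x$.

Since $H_1(\mathbb Z/2;\mathbb Z_{\rm sign})=0$, the map $\mathbb Z^2=H_1(\mathbb Z^2;\mathbb Z)\to H_1(G_\alpha;\det)$ is onto. On $\mathbb Z^2$ the connecting map is $\pm\kappa_\alpha$. So $\ker D$ consists of the sums $\sum_\alpha\kappa_\alpha(m_\alpha,b_\alpha)$. Such a sum is killed by $W_\alpha$ exactly when $m_\alpha\alpha+b_\alpha=0$, that is, when $(m_\alpha,b_\alpha)\in\mathbb Z(N,-a)$. ∎

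Let $((x))=\{x\}-\frac12$ for $x\notin\mathbb Z$, and $((x))=0$ for $x\in\mathbb Z$.

**Lemma 9.** *The functions $k\mapsto B_2(k\alpha)$, for rational $\alpha\in[0,\frac12]$, are linearly independent. So are the functions $k\mapsto((k\alpha))$, for rational $\alpha\in(0,\frac12)$.*

*Proof.* Möbius inversion of the Fourier series of $B_2$ gives the first identity below. The second is a theorem of Davenport [Da].
$$\sum_{m\ge1}\frac{\mu(m)}{m^2}B_2(mx)=\frac{\cos2\pi x}{\pi^2},\qquad\sum_{m\ge1}\frac{\mu(m)}m((mx))=-\frac{\sin2\pi x}{\pi}.$$
A linear relation in either family therefore gives the same relation among the functions $\cos2\pi k\alpha$, or among the functions $\sin2\pi k\alpha$. These are independent. ∎

**Corollary 10.** *The maps $L$, $D$ and $W_\alpha$ ($\alpha\neq0$) are jointly injective on $K$.*

*Proof.* Let $\varphi$ lie in their common kernel. By Proposition 8, its image in $\bar K$ is $\sum_{0<\alpha\le1/2}c_\alpha\lambda_\alpha$. A bounded polynomial is constant, so (3) and Lemma 9 force all $c_\alpha=0$.

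Hence $\varphi$ comes from $\Pi_0$. By unimodular triangulation, it is a combination of a lattice point, an open primitive segment and an open unimodular triangle. Their Ehrhart polynomials $1$, $k-1$ and $\binom{k-1}2$ are independent, so $\varphi=0$. ∎

## 6. Cancellation and the proof of Theorem 2

In this section $n\ge2$, and a *set* means a finite union of relatively open rational simplices in $\mathbb R^n$. Write $X+Y$ for a disjoint union of lattice translates of $X$ and $Y$. Write $X\preceq Y$ if $X$ is $\sim$-equivalent to a subset of $Y$.

**Proposition 11.** *If $X,Y$ are ample sets and $X+R\sim Y+R$, then $X\sim Y$.*

This extends [LTT, Theorem 2.2], which treats full-dimensional lattice polytopes. Like that paper, we use shears away from finitely many rational points. The final exchange of pieces is Zylev's idea [Zy].

Put $|X|_N=|X\cap O_N|$. Möbius inversion of $L_X(k)=\operatorname{vol}(X)k^n+O(k^{n-1})$ gives, as $N\to\infty$,
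$$|X|_N=(\operatorname{vol}X+o(1))\,N^n\prod_{p\mid N}(1-p^{-n}).\tag{5}$$

**Lemma 12.** *Let $z,z'\in O_N$. Some $g\in G$ with $gz=z'$ maps any given closed pointed cone at $z$, minus its apex, into any given nonempty open cone at $z'$. Consequently, if $S$ is an open $n$-simplex with vertex $z'$, then a small punctured cube $U$ centred at $z$ satisfies $U\preceq S$.*

*Proof.* We may assume $z=z'$ and take this point as the origin. If $u$ is an integer vector and $\ell$ is an integer form with $\ell(u)=0$, then the maps $x\mapsto x+jN\ell(x)u$ belong to $G$.

Let $E$ be the closed cone. If $\pm u\notin E$, we can choose $\ell$ positive on $E\setminus\{0\}$. For large $j$, the map then sends $E$ into an arbitrarily narrow cone around $u$. Two such steps reach any open cone.

For the last assertion, move the $2^n$ orthants into disjoint subcones of the cone of $S$. ∎

**Lemma 13.** *If $B$ is ample, $|A|_N\le|B|_N$ for all $N$, and $2(n+1)\operatorname{vol}A<\operatorname{vol}B$, then $A\preceq B$.*

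*Proof.* Partition $B$ into sets $B_0,\dots,B_n$, each of volume greater than $2\operatorname{vol}A$. By (5), for all $N$ beyond some $N_0$, the interior of $B_0$ meets $O_N$ and $|A|_N\le|B_0|_N$. Transfer to $B_0$ the parts of $B$ that lie in tiny cubes around the points of denominator at most $N_0$. The volume inequalities persist. Now $B_0$ is ample and $|A|_N\le|B_0|_N$ for all $N$.

Put $a(x)=|A\cap(x+\mathbb Z^n)|$, and define $b_i$ from $B_i$ in the same way. These functions are Riemann integrable on the torus. So there are trigonometric polynomials $p\ge a$ and $q_i\le b_i$ with $\int q_i>2\int p$ for $1\le i\le n$.

Choose nonparallel integer vectors $u,u'$ that are orthogonal to none of the nonzero frequencies $m$ of these polynomials. Let $M>0$ be a common multiple of all the numbers $m\cdot u$ and $m\cdot u'$. Choose independent integer forms $\ell_1,\dots,\ell_n$ such that each $\ell_i$ vanishes on some $u_i\in\{u,u'\}$. Put $s_i(x)=x+\ell_i(x)u_i$.

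Let $\|\cdot\|$ denote distance to $\mathbb Z$. For rational $\varepsilon>0$, put
$$A_0=\{x\in A:\|M\ell_i(x)\|<\varepsilon\text{ for all }i\}.$$
Partition the rest of $A$ into sets $A_1,\dots,A_n$ with $\|M\ell_i\|\ge\varepsilon$ on $A_i$. We show that $A_i\preceq B_i$ for each $i$.

*The part $A_0$.* For small $\varepsilon$, it lies in an arbitrarily small neighbourhood of a fixed finite set $F$ of rational points. Map $A\cap F$ injectively to points of $B_0$ with the same denominators. Since $B_0$ is ample, we can choose for each $z\in F$ an open $n$-simplex in $B_0$ with a vertex in the orbit of $z$. We choose these simplices disjoint from each other and from the points already used. Lemma 12 gives $A_0\preceq B_0$ for small $\varepsilon$. Fix such an $\varepsilon$.

*The parts $A_i$ with $i\ge1$.* We have $s_i^jx=x+j\ell_i(x)u_i$, and $\|(m\cdot u_i)\ell_i(x)\|\ge\varepsilon/M$ on $A_i$. By summing geometric series, the averages of $p$ and $q_i$ along these orbits converge to their integrals, uniformly on $A_i$. So for some $J$,
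$$\sum_{|j|\le J}b_i(s_i^jx)>\sum_{|j|\le2J}a(s_i^jx)\qquad(x\in A_i).\tag{6}$$

List the finitely many maps $g=s_i^j+t$, with $|j|\le J$ and $t\in\mathbb Z^n$, for which $gA_i$ meets $B_i$. For each $g$ in turn, match every unmatched $x\in A_i$ with $gx$, provided $gx$ is an unmatched point of $B_i$. Each step uses only Boolean operations on sets.

Suppose that $x\in A_i$ stays unmatched. Consider a pair $(j,y)$ with $|j|\le J$ and $y\in B_i\cap(s_i^jx+\mathbb Z^n)$. Then $y$ is matched with some $x'$, by some map $s_i^{j'}+t$. Hence $x'\in A\cap(s_i^{j-j'}x+\mathbb Z^n)$. The assignment $(j,y)\mapsto(j-j',x')$ is injective, because $x'$ determines $y$ and $j'$. This contradicts (6). ∎

*Proof of Proposition 11.* By (5), we can cut $R$ into finitely many pieces $r$, each of which is a point or satisfies
$$(2n+3)\operatorname{vol}r<\operatorname{vol}X,\qquad 2|r|_N\le|X|_N\ \text{ for all }N.$$
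Adding pieces to $X$ and $Y$ preserves these conditions and ampleness. So it suffices to cancel one piece.

Write $U=X\sqcup r=Y'\sqcup r'$, with $Y'\sim Y$ and $r'\sim r$. The set $Y'$ is ample, since $\sim$ preserves ampleness. If two equivalent subsets of $U$ are equal or disjoint, then their complements in $U$ are equivalent. This settles the case of a point.

In the other case put $B=X\cap Y'$. Then $\operatorname{vol}B>2(n+1)\operatorname{vol}r$ and $|B|_N\ge|r|_N$ for all $N$. By (5), the closure of the interior of $B$ misses only finitely many $O_N$.

For such an $N$, Lemma 12 gives open $n$-simplices $S\subset X$ and $gS\subset Y'$ with a vertex in $O_N$. Near these vertices $B$ has empty interior, so we can shrink $S$, keeping that vertex, until both simplices miss $B$. Replace $Y'$ by $(Y'\setminus gS)\cup S$ and $r'$ by $(r'\setminus S)\cup gS$. This adds $S$ to $B$. After finitely many such steps, $B$ is ample.

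Lemma 13 now gives a set $r''\subset B$ with $r''\sim r$. It is disjoint from both $r$ and $r'$. Hence
$$X=U\setminus r\ \sim\ U\setminus r''\ \sim\ U\setminus r'=Y'.\qquad∎$$

*Proof of Theorem 2.* The invariants are defined on $K$, so the conditions are necessary. Conversely, suppose they agree. By Corollary 10,
$$1_P+\sum 1_{R_i}=1_Q+\sum1_{g_iR_i}$$
for some sets $R_i$ and some $g_i\in G$. A common refinement gives $P+\sum R_i\sim Q+\sum R_i$. Proposition 11 gives $P\sim Q$. The same proof applies to any two ample sets in the plane. ∎

## 7. Proof of Theorem 3

### Part (a)

Let $P$ be pseudo-integral, with lattice perimeter $b$. Ehrhart reciprocity gives $L_{\partial P}(k)=L_P(k)-L_P(-k)$. This is a polynomial, so it equals $bk$. An edge of lattice length $l$ contributes at most $lk+1$ points. A non-reticular edge contributes none for infinitely many $k$. Hence all edges are reticular, and $W_\alpha(P)=0$ for $\alpha\ne0$.

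Möbius inversion of $L_P(k)=\operatorname{area}(P)k^2+\frac b2k+1$ gives $|P|_N>0$ for every $N$. So $P$ is ample. Moreover,
$$L_P(k)=|P|_1+|P|_2\,(k-1)+2\operatorname{area}(P)\tbinom{k-1}2 ,$$
and the three coefficients are positive integers.

Let $Q$ be a disjoint union of these numbers of lattice points, open primitive segments and open unimodular triangles. Then $Q$ is ample and $L_Q=L_P$. Both $D$ and the $W_\alpha$ with $\alpha\neq0$ vanish on every disjoint union of open lattice simplices. Part (a) follows from Theorem 2 in its form for ample sets.

### Preparation for (b) and (c)

For a reticular flag $(v,\xi)$, write $v\in t\,(-\xi_2,\xi_1)+\mathbb Z^2$. Call $t\in\mathbb Q/\mathbb Z$ the *position* of the flag. It has the same denominator as $v$. Positions classify reticular flags under the orientation-preserving elements of $G$, and reflections negate positions.

If all jumps of a chain $c$ are reticular, replace each flag among its jumps by its position. Call the result $\delta c\in\mathbb Z[\mathbb Q/\mathbb Z]$.

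Let $P$ be a polygon with reticular edges, and write $\delta\nu(P)=\sum m_t[t]$. A half-open edge that starts at position $t$ and has length $l$ contributes $\lfloor k(t+l)\rfloor-\lfloor kt\rfloor$ to $L_{\partial P}(k)$. The two positions at each vertex have the same denominator. Therefore
$$L_P(k)-L_P(-k)=bk+\sum_tm_t\,((kt)).\tag{7}$$

Fix $N\ge2$ and $v=(1/N,0)$. Taking linear parts identifies the orientation-preserving stabilizer of $v$ with $\Gamma=\Gamma_1(N)$. The full stabilizer is generated by $\Gamma$ and $\iota(x,y)=(x,-y)$. The cusps of $\Gamma$ are the orbits of rational lines through $v$.

Let $\tilde\Gamma$ be the group of all lifts of elements of $\Gamma$ to the universal cover $\mathbb R\to\mathbb S=\mathbb R/2\pi\mathbb Z$. For points $x,y$ lying over rational rays, let $\{x,y\}\in C_v$ be the push-forward of the signed interval from $x$ to $y$. For reticular $x$, put
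$$\Phi(\gamma)=[\{x,\gamma x\}]\in\bar K\qquad(\gamma\in\tilde\Gamma).$$
Since $\{x,y\}+\{y,z\}=\{x,z\}$, the map $\Phi$ is independent of $x$ and is a homomorphism. We need two of its values.

* The deck transformation maps to the class $\mathrm{pt}_N$ of the point $v$.
* Let $s$ be a primitive shear along a line through $v$ of level $\pm\alpha$. Lift it so that it has a fixed point $y$. Then $\Phi(s)=\pm\lambda_\alpha$. For $\alpha\neq0$ this is (4) with $c=\{y,x\}$. For $\alpha=0$ it holds because that chain lies in $\bar Z$.

### Part (b)

Move each non-lattice vertex of $P$ to the appropriate point $(1/N,0)$ by an orientation-preserving element of $G$. This gives $[P]=\sum_N[c_N]$ in $\bar K$, where $c_N$ is a chain at $(1/N,0)$ with reticular jumps.

By (7) and Lemma 9, $m_t=m_{-t}$ for all $t$. So each $\delta c_N$ is symmetric under negation, and its coefficients sum to zero. If an arc $q$ has $\delta q=[t]-[t']$, then $[q-\iota q]=0$ and
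$$\delta(q-\iota q)=[t]+[-t]-[t']-[-t'].$$
By subtracting such chains we may assume $\delta c_N=0$. For $N=2$ this holds already, since there is only one position.

Write $c_N=\sum_i\{x_i,y_i\}$ with reticular endpoints. Since $\delta c_N=0$, there are a permutation $\tau$ and elements $\gamma_i\in\tilde\Gamma$ with $y_i=\gamma_ix_{\tau(i)}$. Hence $[c_N]=\sum_i\Phi(\gamma_i)$.

We now use the following classical facts.

* For $N\le4$, the group $\Gamma_1(N)$ is generated by $\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}1&0\\N&1\end{smallmatrix}\right)$.
* For $N\ge5$, it acts freely on the upper half-plane and all its cusps are regular. The lines through $v$ of level $\pm1/N$ form a single cusp.
* The curve $X_1(N)$ has genus zero exactly when $N\in\mathcal N$.

For $N\in\mathcal N$ with $N\ge5$, the group $\Gamma$ is thus the fundamental group of a punctured sphere. It is generated by primitive shears $s_1,\dots,s_r$, one for each cusp, with $s_1\cdots s_r=1$.

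It follows that $[P]$ lies in the subgroup $\Lambda\subset\bar K$ generated by the $\mathrm{pt}_N$ with $2\le N\in\mathcal N$ and the $\lambda_\alpha$ with $\alpha\in I$. Here $I\subset\mathbb Q\cap(0,\frac12]$ is a sufficiently large finite set. We show that one generator can be dropped for each such $N$.

For $N\ge5$, lift the relation $s_1\cdots s_r=1$ and apply $\Phi$. This gives $\sum_j\pm\lambda_{\alpha_j}\in\mathbb Z\,\mathrm{pt}_N$, where $\alpha_j\in\frac1N\mathbb Z\cap[0,\frac12]$ and $1/N$ occurs exactly once. Taking $N$ in increasing order, we can therefore drop each $\lambda_{1/N}$.

For $N\le4$, put $\alpha=1/N$ and compute $D(\mathrm{pt}_N)$ at the point $(\alpha,\alpha)$. For $N=3$, the fan with rays $e_1,e_2,-e_1-e_2$ gives $3\langle\alpha,\alpha\rangle=0$. For $N=2$ and $N=4$, the coordinate fan gives $2\langle\alpha,-\alpha\rangle$. This is clearly zero for $N=2$. For $N=4$ it is zero by adding the two relations
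$$\langle\pm\alpha,2\alpha\rangle=\langle\alpha,-\alpha\rangle+\langle\mp\alpha,2\alpha\rangle .$$
By Proposition 8, $\mathrm{pt}_N$ is then a combination of the $\lambda$'s, and it can be dropped.

So $\Lambda$ is generated by $|I|$ elements. By (3) and Lemma 9, its image under $L$ has rank at least $|I|$. Hence $L$ is injective on $\Lambda$. Since $L_P\equiv0$, we get $[P]=0$ in $\bar K$, and so $D(P)=0$.

### Part (c)

Let $N\notin\mathcal N$. There is a nonzero cusp form $\phi$ of weight two for $\Gamma_1(N)$ with real Fourier coefficients. Put $z(\xi)=-\xi_2/\xi_1\in\mathbb P^1(\mathbb Q)$ and
$$\omega(v;\xi,\eta)=\operatorname{Re}\int_{z(\xi)}^{z(\eta)}\phi(z)\,dz .$$
This is additive and $\Gamma$-invariant, and it vanishes on half circles. It is also $\iota$-invariant: $\iota$ exchanges the initial and final ends of an arc, and $z\mapsto-\bar z$ negates the real part of the integral. By Lemma 4, it defines an angle function modulo $N$.

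A nonzero holomorphic differential on a compact Riemann surface has a period with nonzero real part. So $\omega(D\Phi(\gamma))\neq0$ for some $\gamma\in\tilde\Gamma$.

Let $c$ be an arc at $v$ of length less than $\pi$, with reticular ends. It is the normal cone at $v$ of a triangle $T_c$ whose other two vertices are lattice points. Then $[T_c]=[c]$ in $\bar K$. The Ehrhart series of $T_c$ has denominator $(1-t)^2(1-t^N)$. So $L_{T_c}$ is a polynomial plus a rational-valued $N$-periodic function.

Reticular rays are dense, so $\{x,\gamma x\}$ is a signed sum of such arcs. Also $\delta\{x,\gamma x\}=0$. By (7), $L_{\Phi(\gamma)}$ is therefore represented by an *even* rational-valued $N$-periodic function. By Lemma 9 and a dimension count, this function is a rational combination of the $B_2(ka/N)$ with $0\le a\le N/2$.

Every level $a/N$ occurs at $v$, with normal $(a,1)$. By (3), some product $\gamma'$ of a positive power of $\gamma$ with lifted shears satisfies $L_{\Phi(\gamma')}\equiv0$. Since $D(\lambda_\alpha)=0$, we still have $\omega(D\Phi(\gamma'))\ne0$.

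Finally, lifted shears along reticular lines lie in $\ker\Phi$. Such a lift has fixed set $y+\pi\mathbb Z$. Its powers move any point at distance less than $\pi$ from $y$ arbitrarily close to $y$. Since reticular $y$ are dense, products of these lifts move any point into any open interval. Multiplying $\gamma'$ on the left by such a product, we arrange that $x<\gamma'x<x+\pi$.

For $c=\{x,\gamma'x\}$, the triangle $T_c$ is then pseudo-integral and has $\omega(D(T_c))\ne0$. Corollary 6 completes the proof. ∎
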